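\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\title[Mean curvature flow under a lower Ricci bound]{Local area bounds for mean curvature flow under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10. Secondary 53C21, 31C12}
\keywords{Mean curvature flow, Ricci curvature, monotonicity formula, clearing-out lemma, single-layer potential}

\begin{document}
\begin{abstract}
Let $M_t^n$ be a smooth mean curvature flow of closed embedded hypersurfaces in a complete manifold. Suppose that the Ricci curvature and the volumes of unit balls are bounded below. We bound the area of $M_t$ in a ball of radius $r$ by a multiple of $r^{n-\varepsilon}$, and we prove Brakke's clearing-out lemma. The constants do not depend on the sectional curvature. Both results come from a new monotonicity formula, which says that the Coulomb energy of the area measure does not increase when the Ricci curvature is nonnegative. A local form of this formula controls the error in Huisken's computation at all but boundedly many scales.
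\end{abstract}
\maketitle

\section{Introduction}
Let $(N^{n+1},g)$ be a complete connected Riemannian manifold, $n\ge2$. Let $M_t$, $0\le t\le T$, be a smooth family of closed embedded hypersurfaces of $N$ that move by their mean curvature vector. We denote the area measure of $M_t$ by $\mu_t$.

In Euclidean space, Huisken's monotonicity formula \cite{Huisken} gives two estimates on which the local theory of the flow rests. First, at a positive time the area in a ball of radius $r$ is at most a multiple of $r^n$. Second, the flow cannot reach a point unless there was a definite amount of area near that point at each earlier time. The second estimate is Brakke's clearing-out lemma \cite{Brakke}. We ask whether these estimates hold under the assumptions
\begin{equation}\label{hyp}
 \Ric\ge-ng,\qquad \Vol B_1(y)\ge v>0\quad\text{for all }y\in N,
\end{equation}
with constants that involve no other information about $N$.

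\begin{theorem}\label{main}
Assume \eqref{hyp} and $0<T\le1$. For $x\in N$, put
\[
 \mathcal I(x)=\int_{M_0}\exp\Bigl(-\frac{\dist(x,y)^2}{2T}\Bigr)\,d\mu_0(y).
\]
\begin{enumerate}
\item[(i)] For every $\varepsilon\in(0,1)$ and $0<r\le\sqrt T$,
\[
 \mu_T(B_r(x))\le C(n,v,\varepsilon)\Bigl(\frac r{\sqrt T}\Bigr)^{n-\varepsilon}\mathcal I(x).
\]
\item[(ii)] If $x\in M_T$, then $\mathcal I(x)\ge c(n,v)\,T^{n/2}$, where $c(n,v)>0$.
\end{enumerate}
If $\Ric\ge0$ and $\Vol B_r(y)\ge vr^{n+1}$ for all $y$ and $r$, both statements hold for every $T>0$.
\end{theorem}

The theorem gives the second estimate in full, and the first with an arbitrarily small loss in the exponent. We do not know whether that loss can be removed. We treat smooth flows only. Statement (ii) needs both the volume bound and codimension one. A short torus factor of a flat manifold is a static flow of small area, and so is the zero section of a rescaled Eguchi--Hanson space.

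Hamilton extended Huisken's formula to manifolds with nonnegative sectional curvature and parallel Ricci tensor \cite{HamMono}. His proof uses the matrix Harnack inequality for the heat kernel \cite{HamHarnack}. On a general closed manifold the same method gives an almost monotone quantity; see also Sun \cite{Sun}. Its error terms depend on the full curvature tensor and on $\nabla\Ric$. One may instead embed $N$ isometrically in a Euclidean space and regard the flow as a forced flow \cite{White,Mramor}. The constants then depend on the embedding. Bernstein and Bhattacharya obtained monotonicity under upper bounds for the sectional curvature \cite{BB}. All these arguments need a pointwise bound for the Hessian of a kernel. A lower Ricci bound controls the Hessian only in $L^2(N)$, and such a bound says nothing directly about its restriction to a hypersurface.

The closest earlier work is that of Deng \cite{Deng}. For $\Ric\ge0$ and Euclidean volume growth, Deng bounded $\int H^2$ from below for every closed embedded hypersurface, and deduced a bound for the existence time of the flow in terms of the initial area. For $n\ge3$, the same paper proves an $L^2$ Michael--Simon inequality. In that setting De Giorgi iteration offers another route to (ii). A Sobolev inequality does not bound area ratios from above, and (i) is our main result.

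\subsection{The Coulomb energy of the flow}
For $\lambda>0$, let $G_\lambda$ be the kernel of $(\lambda-\Delta)^{-1}$ on $N$. The following theorem needs no volume assumption.

\begin{theorem}\label{mono}
Suppose that $\Ric\ge-Kg$ with $K\ge0$. Put
\[
 U(x,t)=\int_{M_t}G_\lambda(x,y)\,d\mu_t(y),\qquad E(t)=\int_{M_t}U\,d\mu_t .
\]
Then
\[
 E'(t)\le(\lambda+K)E(t)-\frac23\int_{M_t}UH^2\,d\mu_t .
\]
In particular, if $\Ric\ge0$ and $N$ has a minimal positive Green's function $G$, then
\[
 t\longmapsto\iint G(x,y)\,d\mu_t(x)\,d\mu_t(y)
\]
is nonincreasing.
\end{theorem}

The function $U$ is a single-layer potential. We integrate Bochner's formula for it on the two sides of $M_t$. This is Reilly's formula \cite{Reilly}, which Choi and Wang applied to a domain bounded by a minimal hypersurface \cite{ChoiWang}. Chen observed that for a single-layer potential the second fundamental form cancels between the two sides \cite[Section~2]{Chen}. Deng used this cancellation for an obstacle problem, and weighted Bochner's formula by a function of the potential. Our inequality \eqref{trace} is a version for the linear potential of the boundary computation in \cite[(3.8) and Lemma~3.9]{Deng}. Section~\ref{sec:energy} combines these two ingredients with the evolution of $E$.

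In Section~\ref{sec:local} we put a cutoff function into the density of the potential. The differential inequality for $E$ then has a superlinear damping term. It bounds the space-time $L^2$ norm of $\nabla^2U$ by the local area alone. Statement (ii) follows because this bound is homogeneous in the area, while the normal derivative of $U$ jumps by one across $M_t$.

In Section~\ref{sec:kernel} we repeat Huisken's computation with the Cheeger--Colding approximation $w$ of $\frac12\dist(x,\cdot)^2$. The main error is the integral of $(\nabla^2w-g)(\nu,\nu)$ over $M_t$. The divergence theorem turns it into an integral over $N$, in which $\nabla^2w-g$ is paired with $\nabla^2U$. So smallness in $L^2(N)$ is enough. Section~\ref{sec:iteration} iterates over scales, and Section~\ref{sec:limits} applies the theorem to Gromov--Hausdorff limits.

\section{Reduction to a single scale}\label{sec:reduction}
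Write $d=n+1$. Let $\nu$ be a local unit normal to $M_t$, let $A(e)=-\nabla_e\nu$, and let $H=\tr A$. The velocity of the flow is $H\nu$. All our integrands are independent of the sign of $\nu$, so $M_t$ need not be two-sided. The letters $C$ and $c$ denote positive constants that depend only on $n$ and $v$, unless other arguments are shown.

For a smooth function $\varphi(y,t)\ge0$, the first variation formula gives
\begin{equation}\label{first}
 \frac d{dt}\int\varphi\,d\mu_t
 =\int\bigl(\partial_t\varphi+H\partial_\nu\varphi-H^2\varphi\bigr)\,d\mu_t
 \le\int\Bigl(\partial_t\varphi+\frac{|\nabla\varphi|^2}{4\varphi}\Bigr)\,d\mu_t .
\end{equation}
Here and below, $|\nabla\varphi|^2/\varphi$ is taken to be zero where $\varphi=0$.

Fix $x\in N$ and write $B_r=B_r(x)$. For $0<r\le\sqrt T$, define
\[
 m(r)=\sup_{T-r^2\le t\le T}\mu_t(B_r).
\]
This function is nondecreasing in $r$.

\begin{lemma}\label{gauss}
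We have $m(\sqrt T)\le e\,\mathcal I(x)$.
\end{lemma}
\begin{proof}
Let $b$ be smooth with $|\nabla b|\le1$, and take $\varphi=\exp(-b^2/(2T-t))$. The right side of \eqref{first} is nonpositive, so $\int\varphi\,d\mu_t$ does not increase. Let $b$ tend to $\dist(x,\cdot)$ uniformly on the compact set swept out by the flow. The limiting function $\varphi$ is at least $e^{-1}$ on $B_{\sqrt T}\times[0,T]$, and its integral at $t=0$ is $\mathcal I(x)$.
\end{proof}

It is therefore enough to compare $m(r)$ at different radii. Suppose that $r\le\sqrt T\le1$. Multiply $g$ and $t$ by $r^{-2}$, and translate time so that the interval $[T-r^2,T]$ becomes $[0,1]$. The new metric has $\Ric\ge-nr^2g$. By the Bishop--Gromov inequality it satisfies \eqref{hyp} with $v$ replaced by $c(n)v$. Thus an estimate proved for $T=r=1$ has a rescaled form at every radius $r\le\sqrt T$. Sections~\ref{sec:local} and~\ref{sec:kernel} prove two such estimates.

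\section{The energy of a single-layer potential}\label{sec:energy}
In this section we assume only that $\Ric\ge-Kg$.

\subsection{Two integral identities}
Let $M$ be a closed embedded hypersurface with area measure $\mu$. Let $f\ge0$ be a smooth function on $N$ that does not vanish identically on $M$. Set
\[
 U(y)=\int_MG_\lambda(y,z)f(z)\,d\mu(z).
\]
Then $U$ is positive, belongs to $H^1(N)$, and satisfies
\begin{equation}\label{weak}
 \int_N\bigl(\langle\nabla U,\nabla\varphi\rangle+\lambda U\varphi\bigr)=\int_Mf\varphi\,d\mu
 \qquad(\varphi\in H^1(N)).
\end{equation}
We use the standard properties of single-layer potentials \cite[Chapters~4, 6 and~7]{McLean}. The function $U$ is continuous, is smooth up to $M$ from each side, and solves $\Delta U=\lambda U$ off $M$. Let $\nu$ point from the side labelled $-$ to the side labelled $+$. The one-sided gradients on $M$ are
\[
 \nabla U_\pm=p+q_\pm\nu,\qquad p=\nabla^MU,\qquad q_\pm=q\mp\frac f2,
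\]
where
\[
 q(y)=\int_M\partial_{\nu(y)}G_\lambda(y,z)f(z)\,d\mu(z).
\]
The symbol $\nabla^2U$ always denotes the classical Hessian on $N\setminus M$. Define
\begin{align*}
 E&=\int_MfU\,d\mu=\int_N\bigl(|\nabla U|^2+\lambda U^2\bigr),\\
 D&=\int_{N\setminus M}\bigl(|\nabla^2U|^2+\Ric(\nabla U,\nabla U)+(K+\lambda)|\nabla U|^2\bigr),\\
 Q&=\int_M\frac fU\Bigl(|p|^2+3q^2+\frac{f^2}4\Bigr)\,d\mu,
 \qquad J=\int_N\frac{|\nabla U|^4}{U^2}.
\end{align*}

\begin{lemma}\label{identities}
These quantities are finite, and
\begin{gather}
 D\le2\int_M\bigl(\langle p,\nabla f\rangle+fHq\bigr)\,d\mu+(\lambda+K)E,\label{reilly}\\
 Q\le D,\qquad J\le4D.\label{trace}
\end{gather}
\end{lemma}
\begin{proof}
Let $Y$ be a vector field that is smooth up to $M$ from each side. If $Y$ and its divergence off $M$ are integrable, then
\begin{equation}\label{div}
 \int_{N\setminus M}\diver Y=\int_M\langle Y_--Y_+,\nu\rangle\,d\mu .
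\end{equation}
This follows from the divergence theorem with cutoffs whose gradients tend uniformly to zero. We apply it to
\[
 Y_1=\nabla^2U(\nabla U,\cdot),\qquad Y_2=\frac{|\nabla U|^2}U\,\nabla U .
\]
Off $M$, their divergences are
\begin{align*}
 \diver Y_1&=|\nabla^2U|^2+\Ric(\nabla U,\nabla U)+\lambda|\nabla U|^2,\\
 \diver Y_2&=\frac{2\nabla^2U(\nabla U,\nabla U)}U+\lambda|\nabla U|^2-\frac{|\nabla U|^4}{U^2}.
\end{align*}
Multiply the first formula by the square of a cutoff supported away from $M$ and integrate. Since $\nabla U\in L^2$, this shows that $D<\infty$. Outside a compact set, $|\nabla U|/U$ is bounded by the Cheng--Yau gradient estimate \cite{ChengYau}. So both fields have the required integrability.

On either side of $M$ we have
\[
 \nabla^2U_\pm(p,\nu)=\langle p,\nabla^Mq_\pm\rangle+\langle Ap,p\rangle,\qquad
 \nabla^2U_\pm(\nu,\nu)=\lambda U-\Delta_MU+Hq_\pm .
\]
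The term containing $A$ is the same on both sides. Since $q_--q_+=f$ and $q_-^2-q_+^2=2fq$,
\[
 \langle Y_{1,-}-Y_{1,+},\nu\rangle=\langle p,\nabla f\rangle+f(\lambda U-\Delta_MU)+2fHq .
\]
Integrate the term with $\Delta_MU$ by parts. Then \eqref{div} gives
\[
 D=2\int_M\bigl(\langle p,\nabla f\rangle+fHq\bigr)\,d\mu+\lambda E+K\int_N|\nabla U|^2,
\]
which proves \eqref{reilly}.

For $Y_2$, use $q_-^3-q_+^3=3fq^2+f^3/4$. The right side of \eqref{div} is then $Q$. Hence
\[
 J+Q\le2\|\nabla^2U\|_{L^2}J^{1/2}+\lambda\|\nabla U\|_{L^2}^2 .
\]
The first term on the right is at most $J+\|\nabla^2U\|_{L^2}^2$, and it is also at most $\frac12J+2\|\nabla^2U\|_{L^2}^2$. Since $D\ge\|\nabla^2U\|_{L^2}^2+\lambda\|\nabla U\|_{L^2}^2$, these two bounds give \eqref{trace}.
\end{proof}

\subsection{The evolution of the energy}
Now let $M=M_t$, and keep $f$ independent of time. Put
\[
 \mathcal H=\int_{M_t}fUH^2\,d\mu_t,\qquad \mathcal G=\int_{M_t}U\,\frac{|\nabla f|^2}f\,d\mu_t .
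\]
If $f$ vanishes on $M_t$, all the quantities above are zero at that time.

\begin{proposition}\label{evolution}
Along the flow,
\begin{equation}\label{evol}
 E'\le-\frac D4+6\mathcal G+\frac32(\lambda+K)E .
\end{equation}
\end{proposition}
\begin{proof}
Write $E$ as a double integral over a fixed parameter manifold. For $y,z\in M_t$, both $G_\lambda(y,z)$ and $\partial_{\nu(y)}G_\lambda(y,z)$ are $O(\dist(y,z)^{1-n})$, uniformly for $0\le t\le T$. Since the velocity is normal, we may differentiate under the integral. By the symmetry of $G_\lambda$,
\[
 E'=2\int_{M_t}\bigl(fHq+UH\,\partial_\nu f\bigr)\,d\mu_t-2\mathcal H .
\]
Young's inequality gives
\[
 2f|Hq|\le\frac{3fq^2}{2U}+\frac23fUH^2,\qquad
 2|p||\nabla f|\le\frac{f|p|^2}{2U}+2U\frac{|\nabla f|^2}f .
\]
Insert both bounds in \eqref{reilly} and use $Q\le D$. After absorbing $D/2$, we get
\begin{equation}\label{DH}
 D\le\frac43\mathcal H+4\mathcal G+2(\lambda+K)E .
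\end{equation}
The first of the two bounds, inserted in the formula for $E'$, gives
\begin{equation}\label{EH}
 E'\le\frac D2-\frac43\mathcal H+2\sqrt{\mathcal G\mathcal H}.
\end{equation}
Thus $E'\le\frac12D-\mathcal H+3\mathcal G$. Bounding $\mathcal H$ from below by \eqref{DH} proves \eqref{evol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mono}]
Take $f=1$, so that $\mathcal G=0$. Substituting \eqref{DH} in \eqref{EH} gives the first assertion. If $K=0$, it shows that $e^{-\lambda t}E(t)$ is nonincreasing. As $\lambda$ decreases to zero, $G_\lambda$ increases to $G$. The second assertion follows by monotone convergence.
\end{proof}

\section{A local bound for the energy}\label{sec:local}
From now on we assume \eqref{hyp}. In this section and the next we take $T=1$, $\lambda=1$ and $K=n$. Write $m=m(1)$. We may suppose that $m>0$.

Choose a smooth function $\eta$ with compact support in $B_1$ such that $0\le\eta\le1$, $\eta=1$ on $B_{1/2}$ and $|\nabla\eta|\le4$. Set
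\[
 k=d+1,\qquad f=\eta^k,\qquad Z=D+E,\qquad \gamma=\frac{d-2}d\in(0,1).
\]
Under \eqref{hyp}, Varopoulos' Sobolev inequality \cite[Chapter~3]{Hebey} states that
\begin{equation}\label{sobolev}
 \Bigl(\int_N|\varphi|^{2/\gamma}\Bigr)^{\gamma}\le C\int_N\bigl(|\nabla\varphi|^2+\varphi^2\bigr)
 \qquad(\varphi\in H^1(N)).
\end{equation}

\subsection{The level sets of the potential}
\begin{lemma}\label{interpolation}
At every time $t\in[0,1]$,
\[
 E+\mathcal G\le C\int_{M_t}U\eta^{k-2}\,d\mu_t\le Cm^2\Bigl(\frac Z{m^2}\Bigr)^{\gamma}.
\]
\end{lemma}
\begin{proof}
The first inequality follows from the choice of $f$. For the second we may assume that $Z>0$. Define
\[
 a(\ell)=\int_{\{U>\ell\}}f\,d\mu_t\le m,\qquad \varphi_\ell=\min\{(U-\ell)_+,\ell\}\qquad(\ell>0).
\]
Use $\varphi_\ell$ in \eqref{weak}. Since $\varphi_\ell\le U$, inequality \eqref{sobolev} gives
\[
 \ell^2\,\Vol\{U>2\ell\}^{\gamma}\le C\ell\,a(\ell).
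\]
Next use $\varphi_{2\ell}$ in \eqref{weak} and apply Cauchy--Schwarz. This gives
\[
 2\ell\,a(4\ell)\le\int_{\{2\ell<U<4\ell\}}|\nabla U|^2+2\ell\int_{\{U>2\ell\}}U
 \le\bigl(4\ell J^{1/2}+2\ell E^{1/2}\bigr)\Vol\{U>2\ell\}^{1/2}.
\]
Put $\beta=\frac1{2\gamma}>\frac12$. As $J\le4D$, the last two displays imply
\begin{equation}\label{recursion}
 a(4\ell)\le C_1Z^{1/2}\Bigl(\frac{a(\ell)}\ell\Bigr)^{\beta}.
\end{equation}
Define $\ell_0$ by the equation $4^{\beta+2\beta^2}C_1Z^{1/2}(m/\ell_0)^\beta=m$. Then $\ell_0=Cm(Z/m^2)^\gamma$. We claim that
\[
 a(\ell)\le m\Bigl(\frac{\ell_0}\ell\Bigr)^{2\beta}\qquad(\ell>0).
\]
This is clear for $\ell\le\ell_0$. If it holds at $\ell$ and $4\ell>\ell_0$, then \eqref{recursion} gives
\[
 a(4\ell)\le m\Bigl(\frac{\ell_0}{4\ell}\Bigr)^{\beta+2\beta^2}\le m\Bigl(\frac{\ell_0}{4\ell}\Bigr)^{2\beta},
\]
because $\beta>\frac12$. The claim follows by induction.

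By H\"older's inequality,
\[
 \int_{\{U>\ell\}}\eta^{k-2}\,d\mu_t\le a(\ell)^{1-2/k}m^{2/k}
 \le m\min\Bigl\{1,\frac{\ell_0}\ell\Bigr\}^{2\beta(1-2/k)} .
\]
The last exponent is $(d^2-d)/(d^2-d-2)$, which is greater than one. Integration over $\ell\in(0,\infty)$ therefore gives $\int U\eta^{k-2}\,d\mu_t\le Cm\ell_0$.
\end{proof}

\subsection{Integration in time}
\begin{proposition}\label{energybound}
We have
\[
 \sup_{1/4\le t\le1}E(t)+\int_{1/4}^1Z(t)\,dt\le Cm^2 .
\]
\end{proposition}
\begin{proof}
Set $y=E/m^2$ and $z=Z/m^2$. Lemma~\ref{interpolation} gives $y\le Cz^\gamma$. Together with \eqref{evol}, it also gives
\begin{equation}\label{ode}
 y'\le-\frac z4+Cz^\gamma\le-\frac z8+C .
\end{equation}
Hence $y'\le C-cy^{1/\gamma}$. Since $1/\gamma>1$, comparison with the corresponding differential equation yields
\[
 y(t)\le C\bigl(1+t^{-\gamma/(1-\gamma)}\bigr),
\]
whatever the value of $y(0)$. So $y\le C$ on $[\frac14,1]$. Integrating \eqref{ode} over this interval bounds the integral of $z$.
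\end{proof}

\begin{proposition}\label{quadratic}
We have $m(\frac14)\le C\,m(1)^2$.
\end{proposition}
\begin{proof}
The term $f^2/4$ in the definition of $Q$ gives
\[
 \mu_t(B_{1/2})^2\le\Bigl(\int f^2\,d\mu_t\Bigr)^2\le\int\frac{f^3}U\,d\mu_t\int fU\,d\mu_t\le4QE\le4Z^2 .
\]
By Proposition~\ref{energybound},
\[
 \int_{1/4}^1\mu_t(B_{1/2})\,dt\le Cm^2 .
\]
Choose a smooth function $0\le\zeta\le1$ with support in $B_{1/2}\times(\frac14,1]$ and with $\zeta=1$ on $B_{1/4}\times[\frac{15}{16},1]$. We can arrange that $|\nabla\zeta|+|\partial_t\zeta|\le C$. Apply \eqref{first} to $\zeta^2$ and integrate in time. For $\frac{15}{16}\le t\le1$ this bounds $\mu_t(B_{1/4})$ by a constant times the last integral.
\end{proof}

\section{The backward heat kernel on an almost conical ball}\label{sec:kernel}
Write $V(r)=\Vol B_r$. We say that $B_1$ is \emph{$\delta$-conical} if
\[
 \Ric\ge-n\delta g\quad\text{on }N,\qquad V(8)\ge(1-\delta)2^dV(4).
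\]

\subsection{An approximation of the squared distance}
The next lemma is the basic almost cone estimate of Cheeger and Colding \cite{CC96}. We include its proof in the form that we need.

\begin{lemma}\label{cone}
For every $\sigma\in(0,1)$ there is $\delta=\delta(n,v,\sigma)\in(0,\sigma)$ with the following property. If $B_1$ is $\delta$-conical, there is a smooth function $w$ on $B_2$ such that
\[
 \Delta w=d,\qquad |\nabla w|\le C,\qquad \bigl|w-\tfrac12\dist(x,\cdot)^2\bigr|\le\sigma .
\]
Moreover, $S=\nabla^2w-g$ and $P=\frac12|\nabla w|^2-w$ satisfy
\begin{equation}\label{small}
 \int_{B_2}\bigl(|S|^2+P^2+(\Ric+n\delta g)(\nabla w,\nabla w)\bigr)\le\sigma .
\end{equation}
\end{lemma}
\begin{proof}
Put $w_0=\frac12\dist(x,\cdot)^2$. By Laplacian comparison, $\omega=d+C\delta-\Delta w_0$ is a nonnegative measure on $B_8$. For almost every $r<8$, its mass on $B_r$ is $(d+C\delta)V(r)-rV'(r)$. Therefore
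\[
 \int_4^8\frac{\omega(B_r)}{r^{d+1}}\,dr\le C\delta+\frac{V(4)}{4^d}-\frac{V(8)}{8^d}\le C\delta,
\]
and hence $\omega(B_4)\le C\delta$.

For small $\delta$, volume comparison gives $V(8)>V(5)$. So there is a point $y$ at distance $5$ from $x$. On $B_4$, the function $b=\dist(y,\cdot)^{-d}$ satisfies $0<b\le1$, $|\nabla b|\le C$ and $\Delta b\ge c$ weakly. Testing the last inequality with $\psi^2$ gives
\[
 \int\psi^2\le C\int|\nabla\psi|^2\qquad(\psi\in H^1_0(B_4)).
\]
Solve $\Delta w=d$ in $B_4$ with $\psi=w_0-w\in H_0^1(B_4)$. The function $w$ is subharmonic, and $w-Cb$ is superharmonic. The maximum principle gives $|w|\le C$. Since $-\Delta\psi=\omega-C\delta$, we obtain
\[
 \int_{B_4}\bigl(\psi^2+|\nabla\psi|^2\bigr)\le C\delta .
\]

The function $w(y)-\frac d2z^2$ is harmonic on $B_4\times\mathbb R$. The Cheng--Yau estimate therefore gives $|\nabla w|\le C$ on $B_3$. Thus $\psi$ is uniformly Lipschitz on $B_3$ and small in $L^2$. By \eqref{hyp} and volume comparison, $|\psi|\le\sigma$ on $B_2$ if $\delta$ is small. Since $|\nabla w_0|^2=2w_0$ almost everywhere, we also have $\int_{B_3}P^2\le C\delta$.

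Finally, Bochner's formula reads
\[
 \Delta P=|S|^2+\Ric(\nabla w,\nabla w).
\]
By \cite[Theorem~6.33]{CC96}, there is a smooth function $0\le\varphi\le1$ with support in $B_3$, equal to one on $B_2$, and with $|\Delta\varphi|\le C$. Multiply by $\varphi$ and integrate by parts twice. The left side of \eqref{small} is then at most $C\sqrt\delta$.
\end{proof}

\subsection{Huisken's computation}
\begin{proposition}\label{step}
There is a constant $C_0=C_0(n,v)$ with the following property. For each $s\in(0,\frac14)$ there is $\delta=\delta(n,v,s)>0$ such that, if $B_1$ is $\delta$-conical, then
\[
 m(s)\le C_0s^n\,m(1).
\]
\end{proposition}
\begin{proof}
Let $0<\sigma\le s^2/2$, to be chosen below, and take $\delta$ and $w$ from Lemma~\ref{cone}. Fix $t_0\in[1-s^2,1]$. For $\frac14\le t\le t_0$, put
\[
 \tau=t_0+s^2-t\in[s^2,1],\qquad \rho=\tau^{-n/2}e^{-w/(2\tau)},\qquad I(t)=\int f\rho\,d\mu_t .
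\]
The function $f$ is the density chosen in Section~\ref{sec:local}.

\smallskip\noindent\emph{The derivative of $I$.}
Take $\varphi=f\rho$ in the equality in \eqref{first}, and add the identity
\[
 0=\int\bigl(\diver_{M_t}(f\nabla\rho)+fH\,\partial_\nu\rho\bigr)\,d\mu_t .
\]
With $h=H-\partial_\nu\rho/\rho$, the result is
\[
 I'=\int\Bigl[f\Bigl(\partial_t\rho+\tr_{M_t}\nabla^2\rho+\frac{(\partial_\nu\rho)^2}\rho\Bigr)
 +\langle\nabla f,\nabla\rho\rangle+\rho h\,\partial_\nu f-f\rho h^2\Bigr]\,d\mu_t .
\]
The last two terms have sum at most $\rho|\nabla f|^2/(4f)$. On the support of $\nabla f$ we have $w\ge\frac18-\sigma\ge\frac1{16}$. There $\rho+|\nabla\rho|\le C$, with a constant independent of $\tau$ and $s$.

The tensor $S$ is trace-free, so $\tr_{M_t}\nabla^2w=n-S(\nu,\nu)$. Direct differentiation gives
\[
 \partial_t\rho+\tr_{M_t}\nabla^2\rho+\frac{(\partial_\nu\rho)^2}\rho
 =\frac\rho{2\tau}S(\nu,\nu)+\frac\rho{2\tau^2}P .
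\]
Let $\chi$ be a smooth cutoff with support in $B_2$, equal to one on $B_1$, and with $|\nabla\chi|\le2$. Put $\psi_1=\chi\rho/(2\tau)$ and $\psi_2=\chi\rho/(2\tau^2)$. These functions and their gradients are bounded by $C(s)$. We have shown that
\begin{equation}\label{Iprime}
 I'\le Cm+\int f\psi_1S(\nu,\nu)\,d\mu_t+\int f\psi_2P\,d\mu_t .
\end{equation}

\smallskip\noindent\emph{The two errors.}
For the last integral, use $\varphi=\psi_2P$ in \eqref{weak}. Since $\nabla P=S(\nabla w,\cdot)$, inequality \eqref{small} gives
\[
 \Bigl|\int f\psi_2P\,d\mu_t\Bigr|\le E^{1/2}\|\psi_2P\|_{H^1}\le C(s)\sqrt\sigma\,Z^{1/2}.
\]
For the other integral, apply \eqref{div} to $Y=\psi_1S(\nabla U,\cdot)$. We have $\nabla U_--\nabla U_+=f\nu$. Also $\diver S=\Ric(\nabla w,\cdot)$, because $\Delta w$ is constant. Hence
\[
 \int f\psi_1S(\nu,\nu)\,d\mu_t
 =\int_{N\setminus M_t}\bigl(\psi_1\langle S,\nabla^2U\rangle+S(\nabla U,\nabla\psi_1)+\psi_1\Ric(\nabla w,\nabla U)\bigr).
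\]
By \eqref{small}, the first two terms contribute at most $C(s)\sqrt\sigma\,Z^{1/2}$. For the third, write $\Ric=R-n\delta g$. The form $R$ is nonnegative, and $\int_NR(\nabla U,\nabla U)\le D$. Cauchy--Schwarz for $R$, together with \eqref{small} and $\delta<\sigma$, gives the same bound.

\smallskip\noindent\emph{Integration in time.}
At $t=\frac14$ we have $\tau\ge\frac34$, so $I(\frac14)\le Cm$. Integrate \eqref{Iprime} and apply Proposition~\ref{energybound}. This gives
\[
 I(t_0)\le Cm+C(s)\sqrt\sigma\int_{1/4}^1Z^{1/2}\,dt\le\bigl(C+C(s)\sqrt\sigma\bigr)m .
\]
Choose $\sigma$ so that $C(s)\sqrt\sigma\le1$. On $B_s$ we have $f=1$ and $w\le s^2$. Thus $I(t_0)\ge e^{-1/2}s^{-n}\mu_{t_0}(B_s)$. Taking the supremum over $t_0$ proves the proposition.
\end{proof}

\section{Iteration over scales}\label{sec:iteration}
We return to a general $T\le1$ and put $R=\sqrt T$. For the upper bound we count the scales at which Proposition~\ref{step} does not apply, as in the quantitative differentiation argument of Cheeger and Naber \cite{CN}.

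\begin{proof}[Proof of Theorem~\ref{main}]
Given $\varepsilon$, choose $s\in(0,\frac14)$ with $C_0\le s^{-\varepsilon}$, and take $\delta$ from Proposition~\ref{step}. Put $r_j=s^jR$. Call an index $j\ge0$ good if
\[
 r_j^2\le\delta\qquad\text{and}\qquad V(8r_j)\ge(1-\delta)2^dV(4r_j).
\]
For a good index, the rescaled ball $B_{r_j}$ is $\delta$-conical. Hence
\[
 m(r_{j+1})\le s^{n-\varepsilon}m(r_j).
\]
For every other index we use $m(r_{j+1})\le m(r_j)$.

The first condition fails for at most $C(n,v,\varepsilon)$ indices. To count the failures of the second, let $V_{-1}(r)$ be the volume of a ball of radius $r$ in hyperbolic $d$-space. The function $\log(V/V_{-1})$ is nonincreasing on $(0,8]$. It tends to zero as $r\to0$ and is at least $\log(v/V_{-1}(8))$ at $r=8$. Since $V_{-1}(8r)\ge2^dV_{-1}(4r)$, each failure lowers this function by at least $\delta$ on $[4r_j,8r_j]$. These intervals are disjoint. So all but $C(n,v,\varepsilon)$ indices are good, and
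\[
 m(r)\le C(n,v,\varepsilon)\Bigl(\frac rR\Bigr)^{n-\varepsilon}m(R)\qquad(0<r\le R).
\]
Lemma~\ref{gauss} now gives (i).

For (ii), put $\Theta(r)=r^{-n}m(r)$. The rescaled form of Proposition~\ref{quadratic} is
\[
 \Theta\Bigl(\frac r4\Bigr)\le C_2\,\Theta(r)^2\qquad(0<r\le R).
\]
If $\Theta(R)\le1/(2C_2)$, induction gives $\Theta(4^{-j}R)\le2^{-j}\Theta(R)$. This is impossible when $x\in M_T$, since $r^{-n}\mu_T(B_r)$ then tends to the volume of the Euclidean unit $n$-ball as $r\to0$. Thus $m(R)>R^n/(2C_2)$, and Lemma~\ref{gauss} gives (ii).

The hypotheses of the last assertion are invariant under scaling and imply \eqref{hyp}. So that assertion follows by rescaling to $T=1$.
\end{proof}

\section{Limits of flows}\label{sec:limits}
The constants in Theorem~\ref{main} are uniform along sequences of manifolds that satisfy \eqref{hyp}. We record what this gives when the curvature of the sequence is unbounded.

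Let $(N_i,x_i)$ satisfy \eqref{hyp} and converge to $X$ in the pointed Gromov--Hausdorff sense. Let $M^i_t$, $0\le t\le T\le1$, be smooth flows of closed embedded hypersurfaces in $N_i$ with initial areas at most $\Lambda$. After passing to a subsequence, the sets $M_T^i$ converge to a closed set $\Sigma\subset X$, and their area measures converge weakly to a measure $\mu$ supported in $\Sigma$.

\begin{proposition}\label{limits}
The $n$-dimensional Hausdorff measure of $\Sigma$ is at most $C(n,v)\Lambda$. The measure $\mu$ vanishes on every Borel set of Hausdorff dimension less than $n$. In particular, it vanishes on the singular set of $X$, and $\Sigma$ has dimension exactly $n$ unless $\mu=0$.
\end{proposition}
\begin{proof}
Consider one of the flows, and let $0<r\le\sqrt T$. Suppose that $\dist(y,x)\le r$ for some $x\in M_T$. Apply Theorem~\ref{main}(ii) to the flow that starts at time $T-r^2$. Since $\dist(x,z)^2\ge\frac12\dist(y,z)^2-r^2$, we get
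\[
 cr^n\le\int\exp\Bigl(-\frac{\dist(y,z)^2}{4r^2}\Bigr)\,d\mu_{T-r^2}(z).
\]
For fixed $z$, the integral of this Gaussian over $y\in N$ is at most $Cr^{n+1}$ by volume comparison. The total area does not increase along the flow. Hence
\[
 \Vol\{y:\dist(y,M_T)\le r\}\le C\Lambda r .
\]
Every ball of radius $r$ has volume at least $cr^{n+1}$. So a $2r$-separated subset of $M_T$ has at most $C\Lambda r^{-n}$ points. The same bound holds for $3r$-separated subsets of $\Sigma$, and the first assertion follows.

Theorem~\ref{main}(i) passes to the limit on open balls. It gives
\[
 \mu(B_r(y))\le C(n,v,\varepsilon)\,\Lambda\Bigl(\frac r{\sqrt T}\Bigr)^{n-\varepsilon}\qquad(y\in X,\ r\le\sqrt T).
\]
Thus $\mu$ vanishes on sets of zero $(n-\varepsilon)$-dimensional Hausdorff measure, for every $\varepsilon\in(0,1)$. Cheeger and Colding proved that the singular set of a noncollapsed Ricci limit of dimension $n+1$ has Hausdorff dimension at most $n-1$ \cite{CC97}. This gives the remaining assertions.
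\end{proof}

\end{document}
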